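\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\KK}{\mathbb K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}

\begin{document}
\title[Mirror symmetry and complete intersections]{Mirror symmetry for cohomological field theories of complete intersection type}
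\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a homogeneous cohomological field theory is a Saito--Givental theory of isolated hypersurface singularities if and only if it is generically semisimple and its Frobenius algebra is a complete intersection. The mirror potential is produced by the proof. There is no restriction on the central charge, on the degrees, or on the number of generators. The main step shows that the genus one potential must have a logarithmic singularity wherever the spectral cover is singular in codimension one. It combines a Chern class inequality for the Dubrovin connection with an inequality for complete intersections, which is proved in positive characteristic. As an application, we determine when generically semisimple quantum cohomology has a smooth spectral cover.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

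\section{Introduction}

A Landau--Ginzburg (LG) mirror theorem identifies an enumerative theory, the A-model, with the B-model of a function with isolated critical points. The B-model is given by K.~Saito's primitive forms \cite{Sa2} in genus zero, and by Givental's formula \cite{Gi} in higher genus. For the Fan--Jarvis--Ruan--Witten (FJRW) theory of an invertible polynomial with its maximal symmetry group, such a theorem was first obtained for the simple singularities \cite{FJR}, and then for the simple elliptic ones \cite{KS,MS}. Li, Li, Saito and Shen \cite{LLSS} passed central charge one with the exceptional unimodular singularities. The theorem was extended to almost all invertible polynomials in \cite{HLSW}, and to all of them, for the algebraic version of the A-model, in \cite{HPSV}.

Each of these proofs starts from a candidate for the mirror, the Berglund--H\"ubsch transpose, and compares correlators on the two sides. They do not explain why a mirror should exist. In this paper we assume only that the A-model is a homogeneous cohomological field theory (CohFT) $\Lambda$ on a purely even vector space $H$. It provides the following data (see Section \ref{sec2}):
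\begin{itemize}
\item A \emph{Frobenius algebra} $(H,\bullet)$, defined by the three-point correlators.
\item A deformation $\cA=(H\otimes\C[[\mathbf t]],\bullet_{\mathbf t})$ of this algebra. Its spectrum is the \emph{spectral cover}.
\item A \emph{genus one potential} $\mathcal F_1\in\C[[\mathbf t]]$.
\end{itemize}
Two conditions are clearly necessary for an LG mirror to exist. Every singularity has a Morsification, so $\cA$ must be generically semisimple. A Jacobi algebra has as many relations as generators, so $(H,\bullet)$ must be a complete intersection. The problem of recognizing LG models from their chiral rings goes back to Lerche, Vafa and Warner \cite{LVW}. For CohFTs it takes the following form.

\begin{ques}\label{ques}
Are these two conditions sufficient?
\end{ques}

Table \ref{tab} lists three theories which are not Saito--Givental theories. Neither condition implies the other, and the last row shows that the answer is negative if only genus zero is available. See \cite{ST} for the second row and \cite{DZ} for the third.

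\begin{table}[h]
\caption{Theories with a singular spectral cover}\label{tab}
\begin{tabular}{|c||c|c|c|}
\hline
 & generically & complete & exists in\\
 & semisimple & intersection & all genera\\ \hline\hline
Topological field theory of $\C[x]/(x^2)$ & no & yes & yes\\ \hline
Gromov--Witten theory of $\mathbb P^1_{2,2,2,2}$ & yes & no & yes\\ \hline
Frobenius manifold $I_2(m)$, $m\geq4$ & yes & yes & no\\ \hline
\end{tabular}
\end{table}

The closest earlier results are due to Hertling. He proved that a generically semisimple F-manifold germ with \emph{smooth} spectral cover is the base of a universal unfolding \cite[Theorem 5.6]{He}. Hertling, Manin and Teleman \cite{HMT} then asked for which varieties quantum cohomology has a smooth spectral cover. Smoothness has been established for flag varieties, by using their geometry \cite{CMPS,PS,LLYZ}.

Hertling also studied the G-function of Dubrovin and Zhang, which is the only candidate for $\mathcal F_1$. Along a divisor of type $I_2(m)$, where two idempotents collide, $dG$ has residue $-(m-2)(m-3)/24m$ \cite{He2}. In general, however, many idempotents can collide along a divisor, at different rates, and there is no normal form to compute with. This is the main difficulty in Question \ref{ques}.

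\subsection*{LG mirror symmetry for complete intersections}
We overcome it by estimating the residue instead of computing it.

\begin{prop}\label{prop-res}
Consider a generically semisimple formal Frobenius manifold with Euler field, whose algebra at the origin is a complete intersection. Let $\mathfrak p\subset\C[[\mathbf t]]$ be a prime of height one. If $\cA_{\mathfrak p}$ is not regular, then the residue of $dG$ along $\mathfrak p$ is a negative rational number.
\end{prop}

In a CohFT all these residues vanish. This leads to our main result, a positive answer to Question \ref{ques}.

\begin{thm}\label{main}
For a homogeneous CohFT $\Lambda$, the following are equivalent.
\begin{enumerate}
\item $\Lambda$ is generically semisimple and $(H,\bullet)$ is a complete intersection.
\item The spectral cover is smooth, that is, $\cA$ is a regular ring.
\item $\Lambda$ is, in all genera, a Saito--Givental theory of a function with isolated critical points.
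\end{enumerate}
\end{thm}

The function in (3) consists of one germ for each local factor of $(H,\bullet)$. Its primitive form is taken in the formally completed Brieskorn lattice; see Definition \ref{def-SG}. In the \emph{conformal} case, where the classes have pure degree as in FJRW theory, we obtain exactly the B-models of \cite{LLSS}.

\begin{cor}\label{cor-conf}
Let $\Lambda$ be a generically semisimple conformal CohFT whose Frobenius algebra is a complete intersection. Then $\Lambda$ is the Saito--Givental theory of a weighted homogeneous polynomial $f$ with a good basis. In particular, its prepotential converges. Up to stable equivalence, $f$ is determined by the ungraded algebra $(H,\bullet)$.
\end{cor}

Thus, for a generically semisimple A-model, a ring isomorphism with $\Jac(W^T)$ implies mirror symmetry with $W^T$ in all genera. No correlator has to be computed. We also solve the problem of \cite{HMT} for all varieties with generically semisimple quantum cohomology. Here the ground field is the algebraic closure of the fraction field of the Novikov ring.

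\begin{cor}\label{cor-GW}
Let $X$ be a smooth projective variety whose even big quantum cohomology is generically semisimple. Its spectral cover is smooth if and only if the small quantum cohomology ring is a complete intersection. This is the case whenever $H^*(X,\C)$ is a complete intersection.
\end{cor}

Generic semisimplicity is a hypothesis throughout. We do not prove it for any new A-model.

The paper is organized as follows. In Section \ref{sec2} we recall the genus one formula and describe $\cA$ along a divisor. The residue of $dG$ has the form $\nu/48-\Theta/4$, where $\nu$ is the order of a discriminant. In Section \ref{sec3} we bound $\nu$ from above by a sum of squared distances between lattices. In Section \ref{sec4} we bound $\Theta$ from below by a sum of the same kind. These two sections share only their notation, and can be read in either order. In Section \ref{sec5} we compare the bounds and construct the mirror.

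\section{A-model: cohomological field theories}\label{sec2}

\subsection{Homogeneous theories}
Let $(H,\eta)$ be a vector space with a nondegenerate symmetric pairing and a basis $\phi_1,\dots,\phi_\mu$. Let
$$\Lambda_{g,n}:H^{\otimes n}\to H^{\rm even}(\overline{\cM}_{g,n},\C)$$
be a CohFT with unit $\phi_1$. We follow the conventions of \cite{PPZ}. The theory is \emph{homogeneous} if there are rational numbers $\hat c$, $q_1=0,q_2,\dots,q_\mu$ and a vector $\beta\in H$ such that
$$\Big((g-1)\hat c+\sum_jq_{a_j}-\deg\Big)\Lambda_{g,n}(\phi_{a_1},\dots,\phi_{a_n})
=p_*\Lambda_{g,n+1}(\phi_{a_1},\dots,\phi_{a_n},\beta).$$
Here $\deg$ multiplies $H^{2d}$ by $d$, and $p$ forgets the last point. We call the theory \emph{conformal} if moreover $\beta=0$ and $q_a>0$ for $a>1$.

Put $B=\C[[t_1,\dots,t_\mu]]$. The shift of $\Lambda$ by $\sum t_a\phi_a$ is a homogeneous CohFT $\Lambda^{\mathbf t}$ over $B$, and $\cA$ is its Frobenius algebra. We identify $\phi_a$ with the vector field $\pa_a=\pa/\pa t_a$. The Euler field and the grading operator are
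$$E=\beta+\sum_a(1-q_a)t_a\phi_a,\qquad V(\phi_a)=(q_a-\hat c/2)\phi_a.$$
The module $\cH=H\otimes B[[z]]$ carries the flat \emph{Dubrovin connection}
$$\nabla_a=\pa_a+z^{-1}\phi_a\bullet_{\mathbf t},\qquad z\nabla_z=z\pa_z-z^{-1}E\bullet_{\mathbf t}+V,$$
and the flat pairing $\eta(s(z),s'(-z))$.

Let $\KK$ be the algebraic closure of the fraction field of $B$. The theory is \emph{generically semisimple} if $\cA\otimes_B\KK\cong\KK^\mu$. A finite-dimensional algebra is a \emph{complete intersection} if each of its local factors has the form $\C[[x_1,\dots,x_n]]/(f_1,\dots,f_n)$. Such presentations lift to flat deformations.

\subsection{Canonical coordinates and genus one}
Assume generic semisimplicity for the rest of this section. Write $\phi\mapsto\phi(i)$, $1\leq i\leq\mu$, for the homomorphisms $\cA\to\KK$. Let $\Delta_i^{-1}$ be the square norm of the $i$-th idempotent, and put
$$u_i=E(i),\qquad u={\rm diag}(u_i),\qquad \Psi_{ia}=\Delta_i^{-1/2}\phi_a(i).$$
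We use the following standard facts \cite{Du,Gi}. The $u_i$ are canonical coordinates:
\begin{equation}\label{can}
du_i=\sum_a\phi_a(i)\,dt_a.
\end{equation}
In particular they are distinct. There is a matrix power series $P=\Psi+O(z)$, with coefficients in a finite extension of the fraction field of $B$, such that
\begin{equation}\label{diag}
P\circ\nabla\circ P^{-1}=d+d(u/z).
\end{equation}
The G-function is defined by
\begin{equation}\label{G}
dG=\frac1{48}\sum_id\log\Delta_i-\frac14\tr\big(V\Psi^{-1}d\Psi\big).
\end{equation}
The last term is the usual $d\log\tau_I=\frac12\sum_{i<j}V_{ij}^2\,d\log(u_i-u_j)$, where $(V_{ij})=\Psi V\Psi^{-1}$. Indeed, $d\Psi\,\Psi^{-1}$ is the skew-symmetric matrix with entries $V_{ij}\,d\log(u_i-u_j)$.

All of this involves only genus zero. If the Frobenius manifold comes from a CohFT, then
\begin{equation}\label{F1}
dG=d\mathcal F_1=\sum_a\Big(\int_{\overline{\cM}_{1,1}}\Lambda^{\mathbf t}_{1,1}(\phi_a)\Big)dt_a
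\end{equation}
by \cite{DZ}. This is also the genus one case of Teleman's theorem, which applies over $\KK$ (see Section \ref{sec-higher}). So in that case $dG$ has coefficients in $B$.

\subsection{The spectral cover along a divisor}
Let $\mathfrak p=(h)\subset B$ be a prime of height one. Choose a coordinate vector field $\pa$ with $\pa h\notin\mathfrak p$. The completion of $B_{\mathfrak p}$ is $k_0[[y]]$, where $k_0=\ker\pa$ and $\pa y=1$. Let $k$ be the algebraic closure of $k_0$. Embed $\KK$ in the field of Puiseux series over $k$, and let $v$ be the order in $y$. The \emph{residue of $dG$ along $\mathfrak p$} is the coefficient of $y^{-1}$ in $dG(\pa)$.

The indices $1,\dots,\mu$ are distributed among the local factors of $\cA\otimes_Bk[[y]]$. For $i\neq j$, put $p_{ij}=v(u_i-u_j)$.

\begin{lem}\label{caustic}
Suppose that $\cA_{\mathfrak p}$ is not regular. Then exactly one local factor $R$ of $\cA\otimes_Bk[[y]]$ has rank $m\geq2$. We have $p_{ij}>0$ if and only if $i$ and $j$ both belong to $R$, and in this case
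\begin{equation}\label{half}
v\big(\phi(i)-\phi(j)\big)\geq p_{ij}/2\qquad\text{for all }\phi\in R.
\end{equation}
\end{lem}

\begin{proof}
Call $\phi=\sum c_a\phi_a$, with $c_a\in k[[y]]$, \emph{tangent} if $v(\sum c_a\pa_ah)>0$. A derivation of $B_{\mathfrak p}$ which preserves $\mathfrak p$ does not decrease $v$ on $\KK$, while $\pa$ decreases a positive order by exactly one. Hence \eqref{can} gives, for every pair with $p_{ij}>0$,
\begin{equation}\label{dich}
v\big(\phi(i)-\phi(j)\big)\ \begin{cases}\geq p_{ij}&\text{if $\phi$ is tangent},\\ =p_{ij}-1&\text{otherwise}.\end{cases}
\end{equation}

By faithful flatness some local factor $R$ is not regular, so it has rank $m\geq2$. If $i,j$ belong to $R$, then $v(\phi(i)-\phi(j))>0$ for all $\phi$. Taking $\phi=E$ and then $\phi=\pa$, we get $p_{ij}>1$. The idempotent of any local factor takes the same value at $i$ and $j$, so it is tangent by \eqref{dich}. By \eqref{dich} again, $p_{ij}=0$ for indices in different factors. The component of $\pa$ in $R$ is not tangent, and it vanishes on the other factors. So \eqref{dich} forces these to have rank one.

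Let $p$ be the minimum of the $p_{ij}$ within $R$. Let $x\in R$ be the component of $\pa$, shifted by a scalar to have trace zero. Then $v(x(i)-x(j))=p_{ij}-1$, and so $v(x(i))\geq p-1>0$. Applying \eqref{dich} to a pair with $p_{ij}=p$ shows that $x^2$ is tangent. Applying it to all pairs then gives
$$v\big(x(i)+x(j)\big)\geq1\qquad(i\neq j).$$
If $m\geq3$, it follows that $v(x(i))\geq1$ for all $i$, and so $p\geq2$. If $m=2$, then $x^2\in k[[y]]$ has order $2(p-1)$. This order is not $1$, since otherwise $R=k[[x]]$ would be regular. So again $p\geq2$. Now $p_{ij}-1\geq p_{ij}/2$, and \eqref{half} follows from \eqref{dich}.
\end{proof}

\section{Complete intersections: an inequality for lattices}\label{sec3}

\subsection{Lattices and trees}
Let $k$ be any field, $\cO=k[[y]]$ and $K=k((y))$. Given two lattices $L,L'$ in a $K$-vector space, there is a basis $e_\gamma$ of $L'$ such that $y^{\lambda_\gamma}e_\gamma$ is a basis of $L$. We call the integers $\lambda_\gamma$ the \emph{invariants} of $(L,L')$, and put
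$$d(L,L')^2=\sum_\gamma\lambda_\gamma^2.$$

A \emph{tree} on $\{1,\dots,m\}$ is a family of nonempty subsets, any two nested or disjoint, which contains the singletons and the whole set (the \emph{root}). A member with at least two elements is \emph{inner}. It is the disjoint union of the maximal members properly contained in it, its \emph{children}.

A \emph{splitting} of a lattice $L\subset K^m$ along the tree is a choice of a lattice $L_C\subset K^C$ for each member $C$, with $L_{\rm root}=L$. For inner $C$ we put
$$L_C'=\bigoplus_{C'\text{ child of }C}L_{C'},\qquad d_C=d(L_C,L_C').$$

Let $R=\cO[[x_1,\dots,x_n]]/(f_1,\dots,f_n)$ be free of rank $m\geq2$ over $\cO$. Suppose that the $f_j$ have $m$ distinct common zeros $a_1,\dots,a_m\in(y\cO)^n$. Evaluation at these points makes $R$ a lattice in $K^m$. Put
$$\nu=\sum_{i=1}^m v\Big(\det\frac{\pa f}{\pa x}(a_i)\Big).$$
Then $\nu>0$, because $R$ is not \'etale over $\cO$.

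\begin{prop}\label{prop-ci}
Take any splitting of $R$ along a tree. Let $\rho_C$ be positive integers attached to the inner members, and put $r_C=\sum_{C'\supseteq C}\rho_{C'}$. Suppose that $a_i\equiv a_j \bmod y^{r_C}$ whenever $i,j\in C$. Then
$$\sum_{C\ \rm inner}\frac{d_C^2}{\rho_C}>\frac\nu6.$$
\end{prop}

We prove this in characteristic $p$, by describing the ring $\cO[[x]]/(f_1^Q,\dots,f_n^Q)$ in two ways, where $Q$ is a power of $p$. Its filtration by truncated symmetric powers is of the kind used by Pink and R\"ossler for the Adams--Riemann--Roch theorem \cite{PR}. The idea of comparing a complete intersection with a monomial one after enlarging the coefficients was suggested by \cite{OA}; no result of that paper is used.

\subsection{Reduction to positive characteristic}
Suppose that $k$ has characteristic zero. Choose monomials $g_1,\dots,g_m$ which form a basis of $R$. Truncate the $f_j$ and the $a_i$ to polynomials, at a high order. Correct each $f_j$ by a combination of the $g_l$, with coefficients in $k(y)$ of high order, so that it vanishes at the new points, and clear denominators.

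The ideal $(y,f_1,\dots,f_n)$ is unchanged, so the new ring is again free on the $g_l$. If the order of truncation is high enough, then the lattice $R$, the number $\nu$ and the congruences are also unchanged.

Choose bases of the $L_C$ with Laurent polynomial entries. All coefficients now lie in a finitely generated subring of $k$. The hypotheses, and the numbers $d_C$ and $\nu$, are determined by finitely many identities, ranks of matrices over $k$, and orders of Laurent polynomials. They are therefore preserved under reduction modulo a general maximal ideal. So we may assume that $k$ has characteristic $p>0$.

\subsection{Frobenius powers}
Let $Q$ be a power of $p$. Below, $\alpha$ runs over $\{0,\dots,Q-1\}^n$, and $N_s$ is the number of $\alpha$ with $|\alpha|=s$. The mean and the variance of $|\alpha|$ are
$$\bar s=n(Q-1)/2,\qquad\sigma^2=n(Q^2-1)/12.$$
Let $T$ be the $K$-span of the monomials $x^\alpha$. For each member $C$ of the tree, put
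$$W_C=K^C\otimes T=\prod_{i\in C}K[x]\big/\big((x_1-a_{i1})^Q,\dots,(x_n-a_{in})^Q\big).$$
Filter $W_C$ by the order of vanishing at the points $a_i$. For a lattice $M\subset W_C$, let $\vol\gr^sM$ be the order of the determinant of $\gr^sM$ in the basis given by the $(x-a_i)^\alpha$ with $|\alpha|=s$. Define
$$\Phi(M)=\sum_s(s-\bar s)\vol\gr^sM.$$
This is additive over partitions of $C$.

\begin{lem}\label{lip}
Let $\lambda_\gamma$ be the invariants of a pair $(M,M')$ of lattices in $W_C$. For every real number $c$,
$$\Phi(M)-\Phi(M')\leq\big(|C|Q^n\sigma^2\big)^{1/2}\Big(\sum_\gamma(\lambda_\gamma-c)^2\Big)^{1/2}.$$
\end{lem}

\begin{proof}
Arrange the $\lambda_\gamma$, and the degrees $s_\gamma$ of a homogeneous basis of $\gr W_C$, in decreasing order. We have $y^{\lambda_1+\dots+\lambda_r}\bigwedge^rM'\subset\bigwedge^rM$. So for a subspace $F$ of dimension $r$, the order of $\det(M\cap F)$ relative to $\det(M'\cap F)$ is at most $\lambda_1+\dots+\lambda_r$. Equality holds for $F=W_C$. Summing over the steps of the filtration, we get
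$$\Phi(M)-\Phi(M')\leq\sum_\gamma(s_\gamma-\bar s)\lambda_\gamma=\sum_\gamma(s_\gamma-\bar s)(\lambda_\gamma-c).$$
Now apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-ci}]
For a lattice $L\subset K^C$, let $L^{(Q)}$ be the lattice spanned by the coordinatewise $Q$-th powers of its elements. This operation multiplies invariants by $Q$. Let $T(a,r)\subset T$ be the lattice spanned by the $((x-a)/y^r)^\alpha$. It depends only on $a$ modulo $y^r$. Put $\rho_C=0$ for singletons. Choose $i\in C$ and define
$$M_C=L_C^{(Q)}\otimes T(a_i,r_C-\rho_C),\qquad M_C'=(L_C')^{(Q)}\otimes T(a_i,r_C),$$
the latter for inner $C$. By the congruences, these lattices do not depend on $i$, and $M_C'$ is the direct sum of the $M_{C'}$ over the children of $C$. Hence
\begin{equation}\label{tele}
\Phi(M_{\rm root})-\sum_i\Phi(M_{\{i\}})=\sum_{C\ \rm inner}\big(\Phi(M_C)-\Phi(M_C')\big).
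\end{equation}
We evaluate the three kinds of terms.

For a singleton, the definition gives $\Phi(M_{\{i\}})=-r_{\{i\}}Q^n\sigma^2$. Note that $\sum_ir_{\{i\}}=\sum_C|C|\rho_C$.

For the root, consider $R^{[Q]}=\cO[[x]]/(f_1^Q,\dots,f_n^Q)$, filtered by the powers of the ideal $(f_1,\dots,f_n)$. As the $f_j$ form a regular sequence, the $s$-th graded piece is free over $R$ on the $f^\alpha$ with $|\alpha|=s$. The $f_j$ are local coordinates over $K$ at each $a_i$. Therefore $R^{[Q]}$ is a lattice in $W_{\rm root}$, and its filtration is the induced one.

The determinant of $GL_n$ acting on the truncated symmetric power of degree $s$ is $\det^{sN_s/n}$. So $\vol\gr^sR^{[Q]}$ is $sN_s\nu/n$ plus $N_s$ times a constant independent of $s$, and
$$\Phi(R^{[Q]})=Q^n\sigma^2\nu/n.$$
On the other hand, $R^{[Q]}$ is spanned by the products $g^Qx^\alpha$, where $g$ is a monomial. In the $i$-th factor of $W_{\rm root}$, the element $g^Q$ is the constant $g(a_i)^Q$. Thus $R^{[Q]}=M_{\rm root}$.

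For an inner member, let $\lambda_\gamma$ be the invariants of $(L_C,L_C')$. Those of $(M_C,M_C')$ are $Q\lambda_\gamma+\rho_C|\alpha|$. Lemma \ref{lip} with $c=\rho_C\bar s$ gives
$$\Phi(M_C)-\Phi(M_C')\leq Q^n\sigma^2\sqrt{|C|^2\rho_C^2+|C|\,d_C^2\,Q^2/\sigma^2}.$$

Substitute in \eqref{tele}, divide by $Q^n\sigma^2$, and let $Q\to\infty$. Since $Q^2/\sigma^2\to12/n$, we obtain
$$\frac\nu n\leq\sum_{C\ \rm inner}\Big(\sqrt{|C|^2\rho_C^2+12|C|d_C^2/n}-|C|\rho_C\Big)\leq\sum_{C\ \rm inner}\frac{6d_C^2}{n\rho_C}.$$
As $\nu>0$, some $d_C$ is nonzero. So the second inequality is strict.
\end{proof}

\section{Dubrovin connection: degeneration along a divisor}\label{sec4}

In this section $k$ is algebraically closed of characteristic zero. Fix a $\Q$-linear map $\pi:k\to\Q$ with $\pi(1)=1$. It plays the role of the real part.

\subsection{Exponential lattices}
Let $u_1,\dots,u_m\in k[[y]]$ be distinct. Equip $K((z))^m$ with the connection $\nabla=d+d(u/z)$.

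\begin{defn}
An exponential lattice with exponents $u_i$ is the $k[[y,z]]$-span $\cM$ of a basis of $K[[z]]^m$ such that:
\begin{enumerate}
\item $\cM$ is stable under $z^2\nabla_z$ and $zy\nabla_y$;
\item the eigenvalues of the residue $N$ lie in $\ker\pi$.
\end{enumerate}
Here $N$ is the endomorphism of $(\cM/y\cM)[z^{-1}]$ induced by $y\nabla_y$. We put $L(\cM)=\cM/z\cM\subset K^m$.
\end{defn}

The eigenvalues of $N$ lie in $k$, since $N$ is horizontal. The definition is preserved by subtracting the same element of $k[[y]]$ from all the $u_i$. It is also preserved by adjoining a root of $y$, which we call a \emph{base change}.

Partition the indices according to the values $u_i(0)$. By the usual formal splitting lemma, the corresponding decomposition of $L(\cM)$ lifts uniquely to a decomposition of $\cM$ stable under $z^2\nabla_z$. Uniqueness over $K$ shows that this is
\begin{equation}\label{split}
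\cM=\bigoplus_C\cM\cap K[[z]]^C.
\end{equation}
The summands are exponential lattices.

Write a basis of $K[[z]]^m$ as a matrix $P=P_0+P_1z+\cdots$. The constant term of the matrix of $z\nabla_z$ in this basis is $V_P=P_0^{-1}[P_1P_0^{-1},u]P_0$. Define
$$\Theta(P)=\res_{y=0}\tr\big(V_P\,P_0^{-1}dP_0\big).$$
This number is unchanged by a common shift of the $u_i$. It is also unchanged if $z$ and $u$ are both divided by a power of $y$.

Let $\omega_P=d(u/z)+dP\,P^{-1}$ be the connection form of $P$, regarded as a form with values in endomorphisms. For two bases,
\begin{equation}\label{cocycle}
\Theta(P)-\Theta(P')=\text{the coefficient of }\frac{dy}y\wedge\frac{dz}z\text{ in }\tr(\omega_P\wedge\omega_{P'}).
\end{equation}
To see this, put $\vartheta=dP\,P^{-1}$ and $\vartheta'=dP'P'^{-1}$. Up to a form with no pole in $z$, the trace equals $\tr(d(u/z)\wedge(\vartheta'-\vartheta))$. Up to an exact form, $\tr(d(u/z)\wedge\vartheta)$ equals $-z^{-1}\tr(u\,\vartheta\wedge\vartheta)$, whose coefficient is $-\Theta(P)$.

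Fix a total order on $k$. An endomorphism $N$ with eigenvalues in $k$ then has a canonical filtration, by the subspaces
$$\ker(N-e)^j+\sum_{e'<e}\ker(N-e')^m.$$
It acts by a scalar on each graded piece. Call a basis \emph{adapted} to $N$ if each of these subspaces is spanned by part of it. If $g$ is the transition matrix between two adapted bases, with diagonal blocks $g_{e,j}$, then
\begin{equation}\label{adapted}
\tr(N\,dg\,g^{-1})=\sum_{e,j}e\;d\log\det g_{e,j}.
\end{equation}

An exponential lattice has a basis $P$ which is adapted to $N$ modulo $y$. For two such bases, the coefficient in \eqref{cocycle} is the residue of \eqref{adapted} with $g\in GL_m(k[[z]])$, which is zero. So $\Theta(\cM):=\Theta(P)$ is well defined. It is additive in \eqref{split} and vanishes in rank one. Under a base change it is multiplied by the degree.

\subsection{Regularity}
We use Kedlaya's theorem \cite{Ke}. For a flat meromorphic connection over a power series ring in two variables over $k$, it provides a sequence of blow-ups with the following property. Formally at each closed point, and after ramification along the polar divisor, the connection is a sum of regular connections twisted by exponentials $e^{\varphi}$. Each nonzero $\varphi$ is a unit divided by a monomial in the equations of that divisor.

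The next lemma is the formal version of Deligne's regularity criterion \cite{De}; compare \cite{An}.

\begin{lem}\label{deligne}
Consider a flat meromorphic connection on a free $k[[y,\lambda]]$-module which is regular at the generic point of every polar branch. If it has at most a logarithmic pole along $y=0$, then the induced connection on this axis is regular singular.
\end{lem}

\begin{proof}
On Kedlaya's blow-up, let $D$ be the sum of the polar divisors of the $\varphi$, counted with multiplicities. It is an effective $\Q$-divisor, and it is exceptional by hypothesis. Let $\Sigma$ be a component of $D$. The product of the leading terms of those $\varphi$ which have a pole along $\Sigma$ gives a nonzero section of a positive multiple of $D|_\Sigma$. Thus $D\cdot\Sigma\geq0$, and negative definiteness gives $D=0$.

So there is a logarithmic lattice $\cD$ at the point where the strict transform of the axis meets the exceptional divisor. Over $k((\lambda))$, the induced connection is a subquotient of $y^{-j}\cD/y^j\cD$ for some $j$, hence regular.
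\end{proof}

\begin{lem}\label{special}
If $u_i(0)=0$ for all $i$, then $\cM/y\cM$ is regular singular at $z=0$.
\end{lem}

\begin{proof}
We pass to the Fourier--Laplace transform. By the Levelt--Turrittin theorem, $z\nabla_z+c$ has a continuous inverse on $(\cM/y\cM)[z^{-1}]$ for a suitable $c\in k$. Put
$$\lambda=-z(z\nabla_z+c),\qquad\pa_\lambda=-z^{-1}.$$
Then $[\pa_\lambda,\lambda]=1$, and both operators commute with $y$ and $\nabla_y$.

The operator $\lambda$ acts on $L(\cM)$ as $u$. So it is topologically nilpotent on $\cM$, which becomes a $k[[y,\lambda]]$-module. On $\cM/y\cM$ it is injective, with cokernel of finite dimension. Hence $\cM$ is finite and free over $k[[y,\lambda]]$. The same holds for each $z^{-j}\cM$.

The reduced polynomial $\chi=\prod_i(\lambda-u_i)$ annihilates $z^{-1}\cM/\cM$. So $\pa_\lambda$ and $y\nabla_y$ map $\cM$ into $\chi^{-1}\cM$. They define a flat connection which is logarithmic along $y=0$. Along each branch $\lambda=u_i$ the transversal operator $\pa_\lambda$ has a simple pole, so the connection is regular there.

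By Lemma \ref{deligne}, the sum $\sum_j(\lambda\pa_\lambda)^j(\cM/y\cM)$ stabilizes after finitely many terms. Since $\lambda\pa_\lambda=z\nabla_z+c-1$, this is the assertion.
\end{proof}

For rational $\tau\geq0$, let $v_\tau$ be the monomial valuation with $v_\tau(y)=1$ and $v_\tau(z)=\tau$. Suppose that $\cM$ is regular along $v_\tau$ and that $\tau\leq v(u_i)$ for all $i$. After a base change, $\tau$ is an integer and $\pi$ takes integer values on the eigenvalues of the residue along $v_\tau$. Then there is a logarithmic lattice along $v_\tau$, namely a Deligne lattice, whose residue has eigenvalues in $\ker\pi$.

Put $z=y^\tau z'$. Let $\cM_\tau$ consist of the elements of $\cM\otimes k[[y,z']][y^{-1}]$ which lie in this lattice. It is reflexive, hence free, over $k[[y,z']]$. Condition (1) can be checked in codimension one. So $\cM_\tau$ is an exponential lattice in the variables $y,z'$, with exponents $u_i/y^\tau$.

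\begin{lem}\label{edge-reg}
If $v(u_i)\geq\ell$ for all $i$, then $\cM$ is regular along $v_\tau$ for $0\leq\tau\leq\ell$.
\end{lem}

\begin{proof}
By Kedlaya's theorem, the irregularity along $v_\tau$ is a continuous piecewise affine function of $\tau$, with finitely many rational breakpoints. It vanishes at $0$. Let $[0,\tau_0]$ be the largest interval in $[0,\ell]$ on which it vanishes.

Suppose that $\tau_0<\ell$. Then Lemma \ref{special} applies to $\cM_{\tau_0}$. Choose a Deligne lattice in $(\cM_{\tau_0}/y\cM_{\tau_0})[z'^{-1}]$. It is stable under $z'\nabla_{z'}$ and under the horizontal endomorphism $N$. Lift a basis of it to $\cM_{\tau_0}[z'^{-1}]$. In this basis the two logarithmic derivations have matrices with entries in $k[[z']]+yz'^{-j}k[[y,z']]$, for some $j\geq1$. These are integral for $v_\tau$ when $\tau_0\leq\tau\leq\tau_0+1/j$, which contradicts the choice of $\tau_0$.
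\end{proof}

\subsection{A Chern class inequality}
Blow up the origin of ${\rm Spec}\,k[[y,w]]$, and let $\Sigma$ be the exceptional curve. Put $w'=w/y$ and $s=y/w$, and let $o\in\Sigma$ be the point $w'=0$. For a $2$-form over $k((w'))((y))$, let $\Res$ denote the coefficient of $\frac{dy}y\wedge\frac{dw}w$.

\begin{lem}\label{chern}
Let $\cD$ be a vector bundle of rank $m$ on the blow-up, trivialized off $\Sigma$. Let
$$H_1\in GL_m\big(k[[w']]((y))\big),\qquad H_2\in GL_m\big(k[s]((w))\big)$$
be bases of $\cD$ on the formal neighbourhoods of $o$ and of $\Sigma\setminus\{o\}$. Put $L=k[[y]]^m$ and $L'=H_1|_{w'=0}\,L$. Then
$$\Res\tr\big(dH_1H_1^{-1}\wedge dH_2H_2^{-1}\big)$$
is an integer, and it is at least $d(L,L')^2$.
\end{lem}

\begin{proof}
Extend $\cD$ trivially to the blow-up of $\mathbb P^2$. The form in the statement is the \v Cech representative of the trace of the square of the Atiyah class, and its residue is $-2\ch_2(\cD)$. For example, $\cO(b\Sigma)$ has $H_1=y^{-b}$ and $H_2=w^{-b}$, and gives $b^2$. (Alternatively, both numbers increase by $2d+1$ when $\cD$ is replaced by the kernel of a surjection onto $\cO_\Sigma(d)$, and such modifications connect $\cD$ to the trivial bundle.)

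By Riemann--Roch, $\ch_2(\cD)$ is unaffected by a change of basis of $k[[y,w]]^m$. So we may assume that $L'=\bigoplus y^{-\kappa_j}k[[y]]e_j$ with $\kappa_1\leq\dots\leq\kappa_m$, where $e_j$ is the standard basis. Filter $\cD$ by the saturations of the spans of $e_1,\dots,e_j$. The graded pieces are $\cO(b_j\Sigma)\otimes I_j$, with $I_j$ an ideal of finite colength. Hence
$$-2\ch_2(\cD)=\sum_jb_j^2+2\sum_j{\rm colength}(I_j)\geq\sum_jb_j^2.$$

Near $o$, the element $y^{-(b_1+\dots+b_j)}e_1\wedge\dots\wedge e_j$ is a section of $\bigwedge^j\cD$. Restricting it to $w'=0$ gives
$$b_1+\dots+b_j\leq\kappa_1+\dots+\kappa_j,$$
with equality for $j=m$. Summation by parts gives $\sum\kappa_j(b_j-\kappa_j)\geq0$. Therefore $\sum b_j^2\geq\sum\kappa_j^2$.
\end{proof}

\begin{lem}\label{edge}
Suppose that $v(u_i)\geq\ell>0$ for all $i$. After a base change, $\cM_\ell$ is defined and
$$\pi\Theta(\cM)-\pi\Theta(\cM_\ell)\geq\frac1\ell\,d\big(L(\cM),L(\cM_\ell)\big)^2.$$
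\end{lem}

\begin{proof}
The first assertion is Lemma \ref{edge-reg}. Put $z=w^\ell$. Let $\cD$ be the reflexive sheaf given by $\cM$ off $\Sigma$, and by the logarithmic lattice along $v_\ell$ at the generic point of $\Sigma$. It is a vector bundle, and at $o$ it is the pullback of $\cM_\ell$. The connection is logarithmic along $s=0$ and along $\Sigma$. Its residues there are the residues $N$ of $\cM$ and $N'$ of $\cM_\ell$.

Let $P^0$ and $P^1=P^0H_1$ be adapted bases of $\cM$ and $\cM_\ell$. Choose a basis $P^2=P^0H_2$ of $\cD$ over $k[s][[w]]$ which is adapted to $N$ on $s=0$ and to $N'$ on $w=0$. This is possible because two flags in the fibre at $s=w=0$ have a common adapted basis, which extends along both curves.

Let $\omega_0,\omega_1,\omega_2$ be the three connection forms. In the basis $P^0$ we have $\omega_j-\omega_0=dH_jH_j^{-1}$. So the integer of Lemma \ref{chern} equals
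\begin{equation}\label{three}
\Res\tr(\omega_0\wedge\omega_1)+\Res\tr(\omega_1\wedge\omega_2)+\Res\tr(\omega_2\wedge\omega_0).
\end{equation}

The first form has poles only along $yw'=0$ near $o$, so its coefficients do not depend on the order of expansion. By \eqref{cocycle}, the first term is $\ell(\Theta(\cM)-\Theta(\cM_\ell))$.

The second form is $\tr(\omega_1\wedge(\omega_2-\omega_1))$. It has a simple pole along $\Sigma$, with residue $\tr(N'dg\,g^{-1})$ for $g=(H_1^{-1}H_2)|_\Sigma$. By \eqref{adapted}, the second term is an integral combination of eigenvalues of $N'$.

The third form has coefficients in $s^{-1}k[s]((w))$, and its residue along $s=0$ is $\pm\tr(N\,dH_2H_2^{-1})$. So the third term is an integral combination of eigenvalues of $N$.

Thus $\pi$ kills the last two terms of \eqref{three}, and it fixes the sum. Lemma \ref{chern} gives the result.
\end{proof}

\subsection{The tree of collisions}
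Suppose that $m\geq2$ and that $v(u_i-u_j)>0$ for all $i,j$. The sets $\{j:v(u_j-u_i)\geq\tau\}$ form a tree on $\{1,\dots,m\}$. For an inner member $C$, let $p_C$ be the minimum of $v(u_i-u_j)$ over $i,j\in C$. Put $\ell_C=p_C-p_{\hat C}$ if $C$ is a child of $\hat C$, and $\ell_{\rm root}=p_{\rm root}$.

\begin{prop}\label{prop-tau}
After a base change, $L(\cM)$ has a splitting along this tree with
$$\pi\Theta(\cM)\geq\sum_{C\ \rm inner}\frac{d_C^2}{\ell_C}.$$
\end{prop}

\begin{proof}
Subtract $u_1$ from all the exponents, and apply Lemma \ref{edge} with $\ell=\ell_{\rm root}$. By \eqref{split}, $\cM_\ell$ is a direct sum of exponential lattices indexed by the children of the root. The summands of rank one have $\Theta=0$. To the others we apply induction on $m$. Only finitely many base changes are needed, and each of them multiplies both sides of the inequality by its degree.
\end{proof}

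\section{Mirror symmetry for theories of complete intersection type}\label{sec5}

\subsection{Smoothness of the spectral cover}

\begin{proof}[Proof of Proposition \ref{prop-res}]
Let $R$ be the local factor of Lemma \ref{caustic}. The presentations of the local factors of $(H,\bullet)$ lift to $\cA$, so $R=k[[y]][[x_1,\dots,x_n]]/(f_1,\dots,f_n)$.

Make a base change such that the coefficients of the matrix $P$ in \eqref{diag} lie in $k((y))$ and all $p_{ij}$ are even. This preserves \eqref{half}, and it multiplies the residue of $dG$ by a positive integer.

The columns of $P$ span an exponential lattice with $N=0$, and $V_P=V$. By Lemma \ref{caustic}, its decomposition \eqref{split} consists of summands of rank one and of a summand $\cM$ with $L(\cM)={\rm diag}(\Delta_i^{-1/2})R$.

The trace of $\cA$ over $B$ is the pairing with the element $(\Delta_i)_i$, so this element generates the different. For a complete intersection, the different is also generated by the Jacobian determinant. Hence $\sum_iv(\Delta_i)=\nu$, and \eqref{G} gives
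$$\res dG=\frac\nu{48}-\frac{\Theta(\cM)}4.$$

Take the splitting of Proposition \ref{prop-tau}, and multiply all its lattices by ${\rm diag}(\Delta_i^{1/2})$. This gives a splitting of $R$ with the same numbers $d_C$. By \eqref{half}, Proposition \ref{prop-ci} applies with $\rho_C=\ell_C/2$. Therefore
$$\pi\Theta(\cM)\geq\frac12\sum_C\frac{d_C^2}{\rho_C}>\frac\nu{12},$$
that is, $\pi(\res dG)<0$. This holds for every choice of $\pi$. On an irrational element of $k$, the map $\pi$ can take any rational value. So the residue is rational and negative.
\end{proof}

\begin{proof}[Proof of $(1)\Rightarrow(2)$ in Theorem \ref{main}]
By \eqref{F1} and Proposition \ref{prop-res}, $\cA$ is regular in codimension one. Let $\cA'$ be a local factor of $\cA$. It is a reduced complete intersection, so its module $\Omega^1$ of continuous differentials has projective dimension at most one. This module is free in codimension one. By the Auslander--Buchsbaum formula it is torsion free.

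By \eqref{can}, the element $dE-\sum\phi_a\,dt_a\in\Omega^1$ is torsion, where $E$ and $\phi_a$ are regarded as elements of $\cA'$. So it vanishes, and
$$\sum_ad\phi_a\wedge dt_a=0\quad\text{in }\Omega^2.$$
The functions $t_a,\phi_a$ embed the Zariski tangent space of $\cA'$ in $\C^{2\mu}$. We have just shown that the image is isotropic, so its dimension is at most $\mu=\dim\cA'$. Hence $\cA'$ is regular.
\end{proof}

For related statements on normal Lagrangian complete intersections, see \cite{SvS}.

\subsection{Mirror symmetry at genus zero}
Let $f$ be a finite collection of function germs on $(\C^n,0)$ with isolated critical points, and let $F(x,\mathbf t)$ be a formal universal unfolding of $f$. The formal Brieskorn lattice $\cH_F^{(0)}$ is the direct sum, over the germs, of the modules
$$\C[[x,\mathbf t,z]]\,d^nx\big/(zd+dF\wedge)\,\Omega^{n-1},$$
where forms and differentials are relative to $\mathbf t$ and $z$. It carries the Gauss--Manin connection $\nabla^{GM}=e^{-F/z}\circ d\circ e^{F/z}$ in $\mathbf t$ and $z$. It also carries the higher residue pairing $K_F$ \cite{Sa2,LLSS}. This pairing is flat, and $z^{-n}K_F$ is perfect.

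\begin{defn}\label{def-SG}
We call $\Lambda$ a Saito--Givental theory of $f$ if:
\begin{enumerate}
\item[(a)] there is a $B[[z]]$-linear isomorphism $\cH\cong\cH_F^{(0)}$ which takes $\nabla$ to $\nabla^{GM}-\frac n2\frac{dz}z$ and $\eta$ to $z^{-n}K_F$;
\item[(b)] the classes $\Lambda^{\mathbf t}_{g,r}$ are given by Givental's formula, for all $g$ and $r$.
\end{enumerate}
\end{defn}

Condition (a) says that the image $\zeta$ of the unit is a formal primitive form, and that it induces the Frobenius manifold of $\Lambda$. The argument below is a formal version of the classical description of simple holonomic systems by oscillatory integrals; compare \cite{Ph}.

\begin{prop}\label{prop-g0}
If $\cA$ is regular, then \textup{(a)} holds for some $f$.
\end{prop}

\begin{proof}
The commuting operators $D_a=z\nabla_a$ act on each $\cH/(\mathbf t,z)^j\cH$. Their generalized eigenspaces decompose $\cH$ into summands, one for each local factor of $\cA$. The summands are stable under $\mathbf t$ and $\nabla$. They are orthogonal, because the leading coefficient in $z$ of the pairing between two of them is $\cA$-balanced. So we may treat a single summand $\cH'$, with eigenvalues $c_a$ and local factor $\cA'$.

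As in the previous proof, the tangent space of $\cA'$ is Lagrangian in $\C^{2\mu}$. It is transversal to the graph of some symmetric matrix $S$. Then the elements $\phi_a-c_a-(S\mathbf t)_a$ are regular parameters of $\cA'$. The operators
$$x_a=D_a-c_a-(S\mathbf t)_a$$
commute with each other and satisfy $[x_a,t_b]=z\delta_{ab}$. They make $\cH'$ a free $\C[[x,z]]$-module of rank one. Let $\epsilon$ be a generator, and write $t_a\epsilon=-h_a(x,z)\epsilon$. Then
$$t_a(g\epsilon)=-\Big(z\frac{\pa g}{\pa x_a}+h_ag\Big)\epsilon.$$

The $t_a$ commute, so $\sum h_adx_a=d\big(f(x)+zh(x,z)\big)$ for some $f$ and $h$. Replacing $\epsilon$ by $e^{-h}\epsilon$, we may assume that $h=0$. Put
$$F=f(x)+\sum_a(x_a+c_a)t_a+\tfrac12\,\mathbf t\cdot S\mathbf t.$$
The $B[[z]]$-linear map $g(x)\,d^\mu x\mapsto g(x)\epsilon$ induces an isomorphism $\cH_F^{(0)}\to\cH'$, which takes $z\nabla^{GM}_a$ to $D_a$.

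Modulo $z$, it identifies the relative Jacobi algebra of $F$ with $\cA'$, and $\pa_aF$ with $\phi_a$. So $f$ has an isolated critical point, and the functions $F$ of all the summands together form a universal unfolding. By finite determinacy, $f$ is a polynomial in suitable formal coordinates.

It remains to compare the $z$-connections and the pairings. An endomorphism of $\cH'$ which commutes with $z$, all $x_a$ and all $t_a$ is multiplication by an element of $\C[[z]]$. Hence
$$z^2\nabla_z=z^2\nabla_z^{GM}+\gamma(z),\qquad z^{-\mu}K_F=\kappa(z)\,\eta,$$
with $\gamma,\kappa\in\C[[z]]$ and $\kappa(0)\neq0$. By adding a constant to $f$ and multiplying $\epsilon$ by a unit of $\C[[z]]$, we arrange that $\gamma=\gamma_1z$ with $\gamma_1\in\C$. Flatness of the two pairings now gives
$$(z\pa_z+2\gamma_1)(z^\mu\kappa)=0.$$
So $\gamma_1=-\mu/2$ and $\kappa$ is constant. Rescaling $\epsilon$ makes $\kappa=1$.
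\end{proof}

\subsection{Mirror symmetry at higher genus}\label{sec-higher}
Teleman's theorem \cite[Theorem 1]{Te}, in the form stated in \cite{PPZ}, says that a homogeneous semisimple CohFT with unit is obtained from its topological part by Givental's formula. The $R$-matrix in the formula is determined by the product and the Euler field.

The field $\KK$ is algebraically closed, of characteristic zero and of the cardinality of the continuum. So it is isomorphic to $\C$, and the theorem applies to $\Lambda^{\mathbf t}$ over $\KK$. See also \cite{CI}.

\begin{proof}[End of the proof of Theorem \ref{main}]
Assume (2). Then $\cA$ is reduced, so $\Lambda$ is generically semisimple. The algebra $(H,\bullet)$ is the quotient of $\cA$ by the regular sequence $t_1,\dots,t_\mu$, so it is a complete intersection. This proves (1). Proposition \ref{prop-g0} and Teleman's theorem prove (3).

Finally, assume (3). Then $\cA$ is the ring of the relative critical locus of a universal unfolding. This locus is smooth, which proves (2).
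\end{proof}

In particular, the total ancestor potential of $\Lambda$ is the value at $\mathbf t=0$ of Givental's potential. This value is the Saito--Givental potential of \cite{LLSS,Mi}.

\subsection{Conformal theories and quantum cohomology}

\begin{proof}[Proof of Corollary \ref{cor-conf}]
The algebra $(H,\bullet)$ is local, so $f$ is a single germ. The class of $f$ in $\Jac(f)$ is $E|_{\mathbf t=0}=0$. By Saito's theorem \cite{Sa1}, $f$ is a weighted homogeneous polynomial in suitable coordinates.

At $\mathbf t=0$, the operator $z\nabla_z^{GM}$ is then the grading operator of the Brieskorn lattice. The images of the $\phi_a$ are eigenvectors of it, and their pairings under $z^{-n}K_f$ are constant. So they form a good basis.

The fundamental solution of the Dubrovin connection along $\mathbf t$ has the form $1+O(z^{-1})$, and it corresponds to $e^{(F-f)/z}$. Hence $\zeta$ is, up to a constant, the solution of the perturbative equation of \cite[Theorem 3.7]{LLSS} for this good basis. This solution is the expansion of an analytic primitive form \cite[Remark 3.8]{LLSS}, which gives the convergence. The last assertion is the Mather--Yau theorem \cite{MY}.
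\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-GW}]
By \cite{HMT}, $X$ has no odd cohomology. The ground field is again isomorphic to $\C$. Over it, the Gromov--Witten classes form a homogeneous CohFT with $\beta=c_1(X)$, whose Frobenius algebra is the small quantum cohomology ring. So Theorem \ref{main} applies. The small quantum cohomology ring is a flat deformation of $H^*(X,\C)$, which gives the last assertion.
\end{proof}

\begin{thebibliography}{HLSW}
\bibitem[An]{An} Y.~Andr\'e, \emph{An algebraic proof of Deligne's regularity criterion}, RIMS K\^oky\^uroku Bessatsu B2 (2007).
\bibitem[CI]{CI} T.~Coates, H.~Iritani, \emph{On the convergence of Gromov--Witten potentials and Givental's formula}, arXiv:1203.4193.
\bibitem[C+]{CMPS} J.~A.~Cruz Morales, A.~Kuznetsov, A.~Mellit, N.~Perrin, M.~Smirnov, \emph{On quantum cohomology of Grassmannians of isotropic lines, unfoldings of $A_n$-singularities, and Lefschetz exceptional collections}, arXiv:1705.01819.
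\bibitem[De]{De} P.~Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.
\bibitem[Du]{Du} B.~Dubrovin, \emph{Geometry of 2D topological field theories}, Lecture Notes in Math. 1620, Springer, 1996.
\bibitem[DZ]{DZ} B.~Dubrovin, Y.~Zhang, \emph{Bihamiltonian hierarchies in 2D topological field theory at one-loop approximation}, arXiv:hep-th/9712232.
\bibitem[FJR]{FJR} H.~Fan, T.~Jarvis, Y.~Ruan, \emph{The Witten equation, mirror symmetry, and quantum singularity theory}, Ann. of Math. 178 (2013).
\bibitem[Gi]{Gi} A.~Givental, \emph{Semisimple Frobenius structures at higher genus}, Int. Math. Res. Not. (2001).
\bibitem[HLSW]{HLSW} W.~He, S.~Li, Y.~Shen, R.~Webb, \emph{Landau--Ginzburg mirror symmetry conjecture}, arXiv:1503.01757.
\bibitem[HPSV]{HPSV} W.~He, A.~Polishchuk, Y.~Shen, A.~Vaintrob, \emph{A Landau--Ginzburg mirror theorem via matrix factorizations}, arXiv:2001.00536.
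\bibitem[He1]{He} C.~Hertling, \emph{Frobenius manifolds and moduli spaces for singularities}, Cambridge Univ. Press, 2002.
\bibitem[He2]{He2} C.~Hertling, \emph{Variance of the spectral numbers}, arXiv:math/0007187.
\bibitem[HMT]{HMT} C.~Hertling, Yu.~Manin, C.~Teleman, \emph{An update on semisimple quantum cohomology and F-manifolds}, arXiv:0803.2769.
\bibitem[Ke]{Ke} K.~Kedlaya, \emph{Good formal structures for flat meromorphic connections, II: excellent schemes}, J. Amer. Math. Soc. 24 (2011).
\bibitem[KS]{KS} M.~Krawitz, Y.~Shen, \emph{Landau--Ginzburg/Calabi--Yau correspondence of all genera for elliptic orbifold $\mathbb P^1$}, preprint, 2011.
\bibitem[LVW]{LVW} W.~Lerche, C.~Vafa, N.~Warner, \emph{Chiral rings in $N=2$ superconformal theories}, Nuclear Phys. B 324 (1989).
\bibitem[LLSS]{LLSS} C.~Li, S.~Li, K.~Saito, Y.~Shen, \emph{Mirror symmetry for exceptional unimodular singularities}, arXiv:1405.4530.
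\bibitem[LLYZ]{LLYZ} C.~Li, Z.~Liu, T.~Y.~Yu, C.~Zhang, \emph{Convergence and semisimplicity of big quantum cohomology of flag varieties}, arXiv:2610.28418.
\bibitem[MY]{MY} J.~Mather, S.~S.-T.~Yau, \emph{Classification of isolated hypersurface singularities by their moduli algebras}, Invent. Math. 69 (1982).
\bibitem[Mi]{Mi} T.~Milanov, \emph{Analyticity of the total ancestor potential in singularity theory}, Adv. Math. 255 (2014).
\bibitem[MS]{MS} T.~Milanov, Y.~Shen, \emph{Global mirror symmetry for invertible simple elliptic singularities}, Ann. Inst. Fourier 66 (2016).
\bibitem[OA]{OA} OpenAI, \emph{Commuting division-coefficient forms and the Artinian Eisenbud--Green--Harris conjecture}, preprint, 2026, github.com/openai/math.
\bibitem[PPZ]{PPZ} R.~Pandharipande, A.~Pixton, D.~Zvonkine, \emph{Relations on $\overline{\mathcal M}_{g,n}$ via 3-spin structures}, arXiv:1303.1043.
\bibitem[PS]{PS} N.~Perrin, M.~Smirnov, \emph{On the big quantum cohomology of coadjoint varieties}, arXiv:2112.12436.
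\bibitem[Ph]{Ph} F.~Pham, \emph{Singularit\'es des syst\`emes diff\'erentiels de Gauss--Manin}, Birkh\"auser, 1979.
\bibitem[PR]{PR} R.~Pink, D.~R\"ossler, \emph{On the Adams--Riemann--Roch theorem in positive characteristic}, Math. Z. 270 (2012).
\bibitem[Sa1]{Sa1} K.~Saito, \emph{Quasihomogene isolierte Singularit\"aten von Hyperfl\"achen}, Invent. Math. 14 (1971).
\bibitem[Sa2]{Sa2} K.~Saito, \emph{Period mapping associated to a primitive form}, Publ. Res. Inst. Math. Sci. 19 (1983).
\bibitem[ST]{ST} I.~Satake, A.~Takahashi, \emph{Gromov--Witten invariants for mirror orbifolds of simple elliptic singularities}, Ann. Inst. Fourier 61 (2011).
\bibitem[SvS]{SvS} C.~Sevenheck, D.~van Straten, \emph{Rigid and complete intersection Lagrangian singularities}, arXiv:math/0311503.
\bibitem[Te]{Te} C.~Teleman, \emph{The structure of 2D semi-simple field theories}, Invent. Math. 188 (2012).
\end{thebibliography}

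\end{document}
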